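\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{introub}{Theorem \ref{thm:tester} (Tolerant tester, informal)}
\newtheorem*{introlb}{Theorem \ref{thm:lb} (Lower bounds, informal)}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\zo}{\{0,1\}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\cC}{\mathcal C}
\newcommand{\one}{\mathbf 1}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\Mon}{\mathrm{Mon}}
\newcommand{\Pen}{\mathrm{Pen}}
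\newcommand{\err}{\mathrm{err}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\Dyes}{\mathcal D_{\mathrm{yes}}}
\newcommand{\Dno}{\mathcal D_{\mathrm{no}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{The Query Complexity of Tolerant Lipschitz Testing\\
with Applications to Monotonicity and Local Filters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to polylogarithmic factors in the exponent, how many queries are needed to estimate the relative Hamming distance from a function $f:\zo^d\to\Z$ to the nearest Lipschitz function within a small additive constant. The answer is $2^{\widetilde\Theta(d^{1/3})}$ for adaptive algorithms and $2^{\widetilde\Theta(\sqrt d)}$ for nonadaptive ones. The previous tester, due to Lange, Linder, Raskhodnikova, and Vasilyan (SODA `25), makes $2^{\widetilde O(\sqrt d)}$ queries and has tolerance ratio $2.01$. Our tester separates any two constant distances, and our lower bounds hold for every constant tolerance ratio. The tester places no restriction on the range of $f$. It also handles values with $\polylog\, d$ bits after the binary point, and arbitrary real values if the Lipschitz constant is allowed a slack of $2^{-\polylog\, d}$.

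The main ingredient is a local solver for directed cut problems on arbitrary graphs of degree $d$, which runs in $\widetilde O(d^{1/3})$ rounds of random-walk sampling. As applications, we show that tolerant monotonicity testing of functions $\zo^d\to\{0,\dots,d\}$ also has query complexity $2^{\widetilde\Theta(d^{1/3})}$, and that distance-respecting local Lipschitz filters need $2^{\Omega(d^{1/3})}$ lookups even on a uniformly random query.
\end{abstract}

\section{Introduction}

We investigate how many queries it takes to estimate how far a function on the hypercube is from being Lipschitz. A function $f:\zo^d\to\R$ is \emph{Lipschitz} if flipping one input bit changes its value by at most $1$. Jha and Raskhodnikova~\cite{JR13} brought this property into property testing because the value of a Lipschitz function can be released with differential privacy after adding little noise. For small constant $\eps$, distinguishing Lipschitz functions from those that are $\eps$-far from Lipschitz takes $\Theta(d)$ queries~\cite{JR13,CS13}.

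Such a tester may reject a function that is corrupted on a tiny fraction of the domain. An \emph{$(\eps_1,\eps_2)$-tolerant} tester~\cite{PRR06} must accept functions at distance at most $\eps_1$ and reject those at distance at least $\eps_2$, each with probability at least $2/3$. Lange, Linder, Raskhodnikova, and Vasilyan~\cite{LLRV25} used their local filters to build an $(\eps,2.01\eps)$-tolerant Lipschitz tester with $2^{\widetilde O(\sqrt d)}$ queries. The exponent has a simple explanation. Most values of a Lipschitz function lie in an interval of length about $\sqrt d$, so the two points that witness a violation can be about $\sqrt d$ apart, and the tester reads whole balls of that radius. The lower bounds in~\cite{LLRV25} concern filters and distribution-free testing. To our knowledge, the best published lower bound for adaptive tolerant testers under the uniform distribution is the $\Omega(d)$ bound for standard testing.

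More has been published on monotonicity, which reduces to the Lipschitz property (see Section~\ref{sec:apps}). Polynomially many queries give an $\widetilde O(\sqrt d)$-factor approximation of the distance to monotonicity~\cite{PRW22,BKR23}, and $2^{\widetilde O(\sqrt d)}$ queries give an additive approximation for Boolean functions (see~\cite{LV23}). Building on~\cite{PRW22}, Chen, De, Li, Nadimpalli, and Servedio~\cite{CDLNS24} proved that \emph{nonadaptive} tolerant monotonicity testers need $2^{\Omega(d^{1/4})}$ queries for constant $\eps_1,\eps_2$.

\subsection{Our Contributions}

We show that $\sqrt d$ is the right exponent only for nonadaptive testers. For adaptive testers, it is $d^{1/3}$.

\subsubsection{Tolerant Lipschitz Testing}

\begin{introub}
For all constants $0\le\eps_1<\eps_2\le1$, there is an $(\eps_1,\eps_2)$-tolerant Lipschitz tester for functions $f:\zo^d\to\frac1m\Z$ with the following query complexity:
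\begin{itemize}
\item \textbf{Adaptive version:} $2^{d^{1/3}\polylog(dm)}$.
\item \textbf{Nonadaptive version:} $2^{\sqrt d\,\polylog(dm)}$.
\end{itemize}
\end{introub}

Both exponents are optimal up to the polylogarithmic factors, already for integer-valued functions and for arbitrarily large constant ratios $\eps_2/\eps_1$.

\begin{introlb}
There is a constant $\eps_0>0$ such that, for every constant $\eps\in(0,\eps_0)$, an $(\eps,\eps_0)$-tolerant Lipschitz tester for functions $f:\zo^d\to\Z$ needs $2^{\Omega(d^{1/3})}$ queries. If it is nonadaptive, it needs $2^{\Omega(\sqrt d)}$ queries.
\end{introlb}

Two regimes are not settled by these theorems. The exponent of our tester grows polynomially with $1/(\eps_2-\eps_1)$, so the tester of~\cite{LLRV25} is better for very small distances. The exponent also grows polynomially with the number $\log m$ of bits of precision. For the exact Lipschitz property of functions with unbounded precision, our lower bounds apply, but the best upper bound we know is still that of~\cite{LLRV25}. All our upper bounds are on the number of queries.

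\subsubsection{Applications}

\paragraph{Real-valued functions.} By rounding, our tester applies to every $f:\zo^d\to\R$. It distinguishes functions that are $\eps_1$-close to Lipschitz from those that are $\eps_2$-far from $(1+\delta)$-Lipschitz with $2^{d^{1/3}\polylog(d/\delta)}$ queries. This is the relaxation that was used for real values in~\cite{JR13}.

\paragraph{Monotonicity.} Estimating the distance to monotonicity of $F:\zo^d\to\{0,\dots,m\}$ within a small additive constant has query complexity $2^{\widetilde\Theta(d^{1/3})}$ for all $m$ from about $d^{1/6}$ to $2^{\polylog\, d}$.

\paragraph{Local filters.} The filter lower bound of~\cite{LLRV25} is attained on an exponentially small fraction of the possible queries. We show that filters that respect Hamming distance up to a constant factor need $2^{\Omega(d^{1/3})}$ lookups on average over the query.

\subsection{Our Techniques}

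\paragraph{Algorithms.} The tester simulates a global iterative algorithm. Each iteration multiplies the cost of the simulation by $\poly(d)$, so we can afford only $\widetilde O(d^{1/3})$ iterations, although information has to travel distance $\sqrt d$. This is possible because a single iteration can solve a Laplacian system by sampling long random walks, as in~\cite{AKP19}.

We first turn the problem into a cut problem, using a standard lifting~\cite{Ish03}. Consider the graph on pairs $(z,t)$ with an edge from $(z,t)$ to $(z',t-1)$ for all neighbors $z,z'$. An integer-valued function $h$ is Lipschitz exactly when no edge leaves the set $\{(z,t):t\le h(z)\}$, and violated pairs correspond to paths. From the directed isoperimetric inequality of Khot, Minzer, and Safra~\cite{KMS18}, we deduce that the violations can be routed by a \emph{spread} flow, one that has Euclidean norm at most $1$ at each vertex. (See~\cite{CS24} for other connections between routing and isoperimetry.) A binary search on $t$ restricts the graph to a part in which the flow has large relative value.

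Accelerated gradient descent, preconditioned by edge conductances $c$, solves such a cut problem in about $\sqrt{\text{energy of the flow}\times\text{weight of the cut}}$ iterations. With unit conductances, the energy per vertex is $O(1)$ but the cut can have weight $d$ per vertex, which gives $\sqrt d$ again. For a parameter $s$, we lower the conductances until \emph{every} directed cut has weight $O(d/s)$, while the part of the flow on edges that carry at most $1/s$ keeps energy $\widetilde O(1)$. The rest of the flow amounts to at most $s$ units at each vertex, and we control it by a separate penalty that costs $\widetilde O(s)$ iterations. The total, $\sqrt{d/s}+s$, is smallest at $s=d^{1/3}$.

Electrical flows with reweighting and with acceleration come from the maximum flow algorithms of~\cite{CKMST11,LRS13}. Our reweighting is close in spirit to the balancing of directed cuts in~\cite{EMPS16,Li26,LW26}, and the iteration that evaluates our penalty resembles those used for Lewis weights~\cite{FLPS22}. Cohen and Roghani~\cite{CR26} recently obtained optimal local algorithms for bipartite matching by simulating a different continuous optimization method.

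\paragraph{Lower bounds.} The nonadaptive bound adapts the control and action variables of~\cite{PRW22}. The adaptive bound starts from random monotone terms~\cite{Tal96} with action variables, as in~\cite{CDLNS24}. An adaptive algorithm can learn any term it meets, along with its action variables, and can then find violated pairs. We do not try to prevent this. Instead, we hide whether the violations created by different terms \emph{share their upper endpoints}. In far instances the terms are independent. In close instances they come in clusters whose upper endpoints overlap heavily, and one member of a cluster gives almost no help in finding another.

\subsection{Preliminaries on Lipschitz Functions and Flows}

We write $|x|$ for Hamming weight, $|x-y|$ for Hamming distance, $t^+=\max(t,0)$, and $t^-=(-t)^+$. Probabilities and expectations over a finite set are uniform. A function is \emph{$m$-Lipschitz} on $X\subseteq\zo^d$ if $|f(x)-f(y)|\le m|x-y|$ for all $x,y\in X$. Every such function extends to an $m$-Lipschitz function on $\zo^d$, namely $z\mapsto\max_{x\in X}(f(x)-m|x-z|)$. Let $\Lip_m$ and $\Mon$ be the sets of real-valued $m$-Lipschitz and monotone functions on $\zo^d$. For a class $\cC$, let $\ell_0(f,\cC)=\min_{h\in\cC}\Pr[f\ne h]$ and $\ell_1(f,\cC)=\min_{h\in\cC}\E|f-h|$. Testers are defined with respect to $\ell_0$.

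\begin{fact}[Robust directed isoperimetry~\cite{KMS18,PRW22}; see {\cite[Theorem 1.2]{BKR23}}]\label{fact:kms}
There is a constant $C$ with the following property. Let $F:\zo^d\to\zo$, assign every edge on which $F$ violates monotonicity to one of its endpoints, and let $n(z)$ be the number of edges assigned to $z$. Then $\ell_0(F,\Mon)\le C\,\E_z\sqrt{n(z)}$.
\end{fact}

\begin{fact}[\cite{BRY14}]\label{fact:layers}
For all $F:\zo^d\to\R$, we have $\ell_1(F,\Mon)=\int_\R\ell_0(\one[F>t],\Mon)\,dt$.
\end{fact}

Let $H=(V,E)$ be a directed graph without loops, with in- and out-degrees at most $d$, where $d\ge2$. The hypercube with both orientations of every edge is an example. For vectors indexed by $V$ \emph{or} by $E$, let $\ip ab=\frac1{|V|}\sum_ia_ib_i$ and $\|a\|^2=\ip aa$. Products and powers of vectors are taken coordinatewise. We write $e\ni u$ if $u$ is the head or the tail of $e$. For $\phi\in\R^V$ and $e=(u,u')$, let $(\nabla\phi)_e=\phi(u')-\phi(u)$. We call $(\nabla\phi)^-$ the \emph{violation vector} of $\phi$.

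\begin{definition}[Directed cut, spread flow]
A \emph{directed cut} is a function $\chi:V\to\zo$ with $\nabla\chi\ge0$. A \emph{flow} $v$ assigns nonnegative weights to simple directed paths, and $v_e$ denotes the total weight of the paths through $e$. The \emph{value} of $v$ is the total weight of all paths divided by $|V|$. The flow is \emph{spread} if, for every vertex $u$, the paths starting at $u$ have total weight at most $1$, so do the paths ending at $u$, and $\sum_{e\ni u}v_e^2\le1$.
\end{definition}

\subsection{Preliminaries on Local Computation and Convex Optimization}

Fix a parameter $N\ge d$. We describe an algorithm as a sequence of \emph{tables}, the first of which is the input. A \emph{round} creates a new table, each entry of which is determined by its own random bits and by $N^{O(1)}$ adaptively chosen entries of earlier tables. When the tables are indexed by the vertices or edges of a graph, the \emph{radius} of the round bounds the undirected distance between an entry and the entries it reads. The tables are never written out. As in~\cite{PR07}, an entry is evaluated recursively when it is first needed and is then stored. Thus, after $\rho$ rounds, one entry costs $N^{O(\rho)}$ queries to the input.

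A convex function $F$ is \emph{$L$-smooth} with respect to a Euclidean norm $|\cdot|$ if $\frac L2|\cdot|^2-F$ is convex, and \emph{$\mu$-strongly convex} if $F-\frac\mu2|\cdot|^2$ is convex. Smooth functions are differentiable. We write $F'$ for the gradient with respect to $\ip\cdot\cdot$.

\begin{fact}[One accelerated step~\cite{Nes04,WRJ21}]\label{fact:agd}
Let $F$ be $L$-smooth and $\mu$-strongly convex with respect to a Euclidean norm $|\cdot|$, with minimizer $\phi^*$. Let $\omega=\sqrt{\mu/L}$ and $\cE(\phi,\zeta)=F(\phi)-F(\phi^*)+\frac\mu2|\zeta-\phi^*|^2$. Given $\phi$ and $\zeta$, let $\psi=(\phi+\omega\zeta)/(1+\omega)$, and let $G$ be the gradient of $F$ at $\psi$ with respect to the inner product of $|\cdot|$. Then
\[
\cE\big(\psi-G/L,\ (1-\omega)\zeta+\omega\psi-(\omega/\mu)G\big)\le(1-\omega)\,\cE(\phi,\zeta).
\]
\end{fact}

\section{Local Solver for Directed Cuts}\label{sec:solver}

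This section uses no property of the hypercube. A \emph{loss} on $H$ is a function $\cL(\phi)=\E_{u\in V}\,\cL_u(\phi(u))$, where each $\cL_u:\R\to[0,\infty)$ is convex, has a $1$-Lipschitz derivative, and satisfies $\cL_u(0)\le1$. The solver finds a function that is nearly as good for the loss as every directed cut, and that nearly does not decrease along any spread flow.

\begin{theorem}[Local solver]\label{thm:solver}
Let $d^{1/3}\le s\le\sqrt d$, $\eta\in(0,1)$, and $N\ge d/\eta$. Given tables for the adjacency lists of $H$ and for a loss $\cL$, Algorithm~\ref{alg:solver} creates a table $\phi\in\R^V$ with the following properties. The last two hold with probability at least $1-1/N$.
\begin{itemize}
\item \textbf{Efficiency:} It uses $s\cdot\poly(\eta^{-1}\log N)$ rounds, each of radius $O(ds^{-2}\log N)$.
\item \textbf{Optimality:} $\ip{\cL'(\phi)}{\phi-\chi}\le\eta$ for all directed cuts $\chi$.
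\item \textbf{Feasibility:} $\ip v{(\nabla\phi)^-}\le2\eta$ for all spread flows $v$.
\end{itemize}
\end{theorem}

We first construct the penalty for violations, then give a local minimization routine, and finally combine the two. For a vector of \emph{conductances} $c\in(0,1]^E$, define the norm
\[
\|\phi\|_c^2=\|\phi\|^2+s^{-2}\ip c{(\nabla\phi)^2}.
\]
It satisfies $\|\phi\|^2\le\|\phi\|_c^2\le(1+4d)\|\phi\|^2$.

\subsection{The Penalty}

The next lemma gives a function that charges violations to vertices. Its smoothness is logarithmic in $d$, whereas the sum of squared violations is only $O(d)$-smooth. Let $\kappa=\eta/s$.

\begin{lemma}[Vertex penalty]\label{lem:P}
There is a convex function $P:\R^V\to[0,\infty)$ such that:
\begin{enumerate}
\item $P(\phi)$ is a nondecreasing function of the violation vector $b=(\nabla\phi)^-$, and $P(\phi)=0$ if $b=0$.
\item For every $\phi$, there is $a\in\R_{\ge0}^V$ with $\|a\|^2\le2P(\phi)$ and $b_e\le a_u+a_{u'}+\kappa$ for all $e=(u,u')$.
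\item $P$ is $O(\log d)$-smooth with respect to $\|\cdot\|$.
\item If $\|\phi\|\le N^{O(1)}$, then $P'(\phi)$ can be computed with error $N^{-C}$, for any constant $C$, in $O(\log^3N)$ rounds of radius $O(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $p=\lceil\log_2(2d)\rceil\ge2$. For $a\ge0$ and $e=(u,u')$, let $\alpha_e=a_u+a_{u'}+\kappa$ and $\theta_e=b_e/\alpha_e$. Define
\[
J(\phi,a)=\frac12\|a\|^2+\frac1{p|V|}\sum_e\frac{b_e^{p+2}}{\alpha_e^p},
\qquad P(\phi)=\min_{a\ge0}J(\phi,a).
\]
The function $b^{p+2}/\alpha^p$ is the square of the perspective of $b^{p/2+1}$, so it is jointly convex. It is also nondecreasing in $b$. Hence $J$ is jointly convex, $P$ is convex, and Item 1 holds.

The gradient of $J$ in $a$ is $a-D(a)$, where
\begin{equation}\label{eq:D}
D_u(a)=\sum_{e\ni u}\frac{b_e^{p+2}}{\alpha_e^{p+1}}\ \ge\ (a_u+\kappa)\sum_{e\ni u}\theta_e^{p+2}.
\end{equation}
The minimizer $a^*$ satisfies $a^*=D(a^*)$. This includes the coordinates with $a_u^*=0$, where optimality gives $D_u\le0$. By \eqref{eq:D}, at $a^*$ we have $\sum_{e\ni u}\theta_e^{p+2}\le1$ for all $u$. In particular, $\theta_e\le1$, which proves Item 2.

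Separating the edges with $\theta_e\ge1/2$ from the others gives $\sum_{e\ni u}\theta_e^p\le4+2d\cdot2^{-p}\le5$. So the second derivative of $J(\cdot,a^*)$ at $\phi$ in a direction $h$ is
\[
\tfrac{(p+2)(p+1)}p\ip{\theta^p}{(\nabla h)^2}\le60p\|h\|^2 .
\]
Thus, at every point, $P$ is touched from above by a twice continuously differentiable function whose Hessian at that point is at most $60p$. Along every line, the continuous function $30p\|\cdot\|^2-P$ therefore has nonnegative lower second symmetric derivative everywhere, and so it is convex. This proves Item 3. It also follows that $P'(\phi)$ is the gradient of the touching function:
\begin{equation}\label{eq:Pgrad}
\ip{P'(\phi)}h=-\tfrac{p+2}p\ip{b\,\theta^p}{\nabla h},\qquad\text{with $\theta$ evaluated at $a^*$.}
\end{equation}

For Item 4, start from $a_u=\sum_{e\ni u}b_e$ and repeat $a\gets(1-t_0)a+t_0D(a)$, where $t_0=1/(20p^2)$. We claim that $D(a)\le4pa$ throughout. Initially $\theta\le1$, so $D(a)\le a$. Suppose the inequality holds at $a$, and let $\tilde a=(1-t)a+tD(a)$ with $0\le t\le t_0$. Each $\alpha_e$ shrinks by a factor of at most $1-t$, so
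\[
D(\tilde a)\le(1-t)^{-(p+1)}D(a)\le(1+2(p+1)t)D(a)\le(1-t+4pt)D(a)\le4p\,\tilde a.
\]
By \eqref{eq:D}, $\sum_{e\ni u}\theta_e^{p+2}\le4p$ along the whole step. The Hessian of $J$ in $a$ is the quadratic form $\|h\|^2+\frac{p+1}{|V|}\sum_{e=(u,u')}\theta_e^{p+2}(h_u+h_{u'})^2$, so along the step it lies between $1$ and $1+8p(p+1)\le1/t_0$. Each step is a gradient step of size $t_0$, and hence multiplies $\|a-D(a)\|$ by at most $1-t_0$. This norm is initially $N^{O(1)}$, and it bounds $\|a-a^*\|$ by strong convexity. So $O(p^2\log N)$ steps approximate $a^*$ to any inverse polynomial error. Finally, the derivative of $b_e\theta_e^p$ in $\alpha_e$ is $-p\theta_e^{p+1}$, which has absolute value at most $4p^2$ between $a$ and $a^*$. Using $a$ in \eqref{eq:Pgrad} thus causes an error of at most $\poly(d)\|a-a^*\|$.
\end{proof}

The full penalty is
\[
\Pen_c(\phi)=\ip c{((\nabla\phi)^-)^2}+s^2P(\phi).
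\]
It is convex and $O(s^2\log d)$-smooth with respect to $\|\cdot\|_c$. For a flow $v$, we measure the cost of using conductances smaller than $1$ by
\[
K(v,c)=3+s^{-1}\ip v{1/c-1}.
\]

\begin{claim}\label{claim:dominate}
For all spread flows $v$ and all $\phi$, we have $\ip v{(\nabla\phi)^-}\le\sqrt{K(v,c)\,\Pen_c(\phi)}+\eta$.
\end{claim}

\begin{proof}
Let $b=(\nabla\phi)^-$ and $K=K(v,c)$. Split the vector $(v_e)$ as $v^{\mathrm L}+v^{\mathrm H}$, where $v^{\mathrm L}$ keeps the entries that are at most $1/s$. Then $\ip{(v^{\mathrm L})^2}{1/c}\le\|v\|^2+s^{-1}\ip v{1/c-1}\le K-2$, so $\ip{v^{\mathrm L}}b\le\sqrt{(K-2)\ip c{b^2}}$. At every vertex, $\sum_{e\ni u}v^{\mathrm H}_e\le s\sum_{e\ni u}v_e^2\le s$. With $a$ from Item 2 of Lemma~\ref{lem:P}, this gives $\ip{v^{\mathrm H}}b\le s\,\E_ua_u+s\kappa\le\sqrt{2s^2P(\phi)}+\eta$. Add the two bounds and apply the Cauchy--Schwarz inequality.
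\end{proof}

\subsection{Local Minimization}

\begin{lemma}[\textsc{Minimize}]\label{lem:minimize}
Let $F:\R^V\to[0,\infty)$ be $L$-smooth and $\mu$-strongly convex with respect to $\|\cdot\|_c$, where $F(0)\le1$ and $L,1/\mu\le N^{O(1)}$. Suppose that $c$ is given as a table and that $F'$ can be computed as in Item 4 of Lemma~\ref{lem:P}. Then $O(\sqrt{L/\mu}\,\log^4N)$ rounds of radius $O(ds^{-2}\log N)$ create a table $\phi$ such that, with probability at least $1-N^{-10}$,
\[
F(\phi)\le2\qquad\text{and}\qquad|\ip{F'(\phi)}h|\le N^{-10}\|h\|_c\quad\text{for all }h.
\]
\end{lemma}

\begin{proof}
Let $\Delta$ be the symmetric Laplacian defined by $\ip\phi{\Delta\phi}=\ip c{(\nabla\phi)^2}$, and let $M=I+s^{-2}\Delta$. The gradient of $F$ with respect to $\|\cdot\|_c$ is $M^{-1}F'$. The matrix $Q=I-\Delta/(2d)$ is symmetric and stochastic, and
\[
M^{-1}=(1-\beta)\sum_{j\ge0}\beta^jQ^j,\qquad\text{where }\beta=\frac{2d}{2d+s^2}.
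\]
To apply $M^{-1}$ to a table $h$, truncate the series after $O(ds^{-2}\log N)$ terms, and estimate the terms $(Q^jh)(u)$ from $n$ independent walks that start at $u$ and have transition matrix $Q$. By Jensen's inequality, the variance of the resulting estimate at $u$ is at most $\frac1n(M^{-1}(h^2))(u)$. Its average over $u$ is at most $\|h\|^2/n$. By Markov's inequality, for any constant $C$, one round with $n=N^{O(1)}$ computes $M^{-1}h$ with error $N^{-C}\|h\|$, except with probability $N^{-C}$.

Iterate the step of Fact~\ref{fact:agd} from $(0,0)$, using these approximate gradients. Initially $\cE\le2$. Within distance $1$ of the set $\{\cE\le3\}$, all iterates and gradients have norm $N^{O(1)}$, and $\cE$ is $N^{O(1)}$-Lipschitz. So, for any constant $C'$, we can choose the accuracy so that each step takes $\cE$ to at most $(1-\omega)\cE+\omega N^{-C'}$, and so that all steps succeed with probability at least $1-N^{-10}$. After $O(\omega^{-1}\log N)$ steps, $\cE\le2N^{-C'}$. The lemma follows because $F(\phi)\le1+\cE$ and, by smoothness, $|\ip{F'(\phi)}h|\le\sqrt{2L\cE}\,\|h\|_c$.
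\end{proof}

\subsection{Analysis of the Solver}

The solver first chooses the conductances. It repeatedly looks for a function $\psi$ that rarely decreases but increases noticeably on many edges. A spread flow cannot use those edges much, so their conductances can be lowered.

\begin{algorithm}[H]
\caption{\textsc{Solve}$(H,\cL)$}\label{alg:solver}
\textbf{Input:} Graph $H$, loss $\cL$, parameters $s,\eta,N$\\
\textbf{Subroutine:} \textsc{Minimize} (see Lemma~\ref{lem:minimize}), run with the current conductances $c$\\
\textbf{Output:} A table $\phi\in\R^V$
\begin{algorithmic}[1]
\State Set $c_e\gets1$ for all $e\in E$, and set $T\gets\lceil\log_{4/3}d\rceil$
\For{$T$ iterations}
\State $\psi\gets\textsc{Minimize}(F_1)$, where $F_1(\psi)=\Pen_c(\psi)+\frac1d\|(1-s\,c\,\nabla\psi)^+\|^2+\|\psi\|_c^2$
\State Halve $c_e$ for every edge with $s\,c_e(\nabla\psi)_e\ge1/2$
\EndFor
\State \Return $\textsc{Minimize}(F_2)$, where $F_2(\phi)=\cL(\phi)+2(3T+2)^2\eta^{-2}\,\Pen_c(\phi)+\frac\eta{50}\|\phi\|_c^2$
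\end{algorithmic}
\end{algorithm}

Both objectives are nonnegative and at most $1$ at zero. Since $s^2\le d$ and $c\le1$, the middle term of $F_1$ is $2s^2$-smooth with respect to $\|\cdot\|_c$. So Lemma~\ref{lem:minimize} applies to both objectives, with $L/\mu\le s^2\poly(\eta^{-1}\log d)$. In the next two claims, we assume that all calls to \textsc{Minimize} succeed. In particular, $\Pen_c(\psi)\le2$ and $\|\psi\|_c\le\sqrt2$ in every iteration.

\begin{claim}[Flows stay cheap]\label{claim:flows}
After the loop, $K(v,c)\le(3T+2)^2$ for all spread flows $v$.
\end{claim}

\begin{proof}
Initially $K=3$. Halving $c_e$ increases $1/c_e$ by $1/c_e\le2s(\nabla\psi)_e$. So one iteration increases $K$ by at most $2\ip v{(\nabla\psi)^+}=2\ip v{\nabla\psi}+2\ip v{(\nabla\psi)^-}$. The sum of $\nabla\psi$ along a path telescopes, and the net weight of paths ending at each vertex lies in $[-1,1]$. Hence $\ip v{\nabla\psi}\le\|\psi\|\le\sqrt2$. By Claim~\ref{claim:dominate}, $\ip v{(\nabla\psi)^-}\le\sqrt{2K}+1$. As $K\ge3$, the increase is at most $6\sqrt K$, so $\sqrt K$ grows by at most $3$ per iteration.
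\end{proof}

\begin{claim}[Cuts become light]\label{claim:cuts}
After the loop, $\|\chi\|_c\le5$ for all directed cuts $\chi$.
\end{claim}

\begin{proof}
Fix $\chi$ and an iteration. Let $I=s^{-2}\ip c{\nabla\chi}$, so that $\|\chi\|_c^2\le1+I$. Let $I'$ be the contribution to $I$ of the edges that are not halved in this iteration. We bound the derivatives of the three terms of $F_1$ at $\psi$ in the direction $\chi$. Adding a positive multiple of $\chi$ increases no violation, so the first derivative is at most $0$. The second is
\[
-\tfrac{2s}d\ip{c\,(1-s\,c\,\nabla\psi)^+}{\nabla\chi}\le-\tfrac{s^3}dI'\le-I',
\]
where we used $s\ge d^{1/3}$. The third is at most $2\|\psi\|_c\|\chi\|_c\le3\|\chi\|_c$. By Lemma~\ref{lem:minimize}, their sum is at least $-\|\chi\|_c$. Therefore $I'\le4\sqrt{1+I}$, and the new value of $I$ is
\[
\frac{I+I'}2\le\frac I2+2\sqrt{1+I}\le\frac34I+5.
\]
Initially $I\le d$, so after $T$ iterations $I\le21$.
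\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:solver}]
The efficiency bound and the success probability follow from Lemma~\ref{lem:minimize}, applied $T+1$ times. The output satisfies $F_2(\phi)\le2$, so $\Pen_c(\phi)\le\eta^2/(3T+2)^2$ and $\|\phi\|_c\le10/\sqrt\eta$. Feasibility follows from Claims~\ref{claim:dominate} and~\ref{claim:flows}. For optimality, let $G=F_2-\cL$, a nonnegative convex function. A directed cut has no violations, so $G(\chi)\le\eta/2$ by Claim~\ref{claim:cuts}. Thus
\[
\ip{\cL'(\phi)}{\phi-\chi}=\ip{F_2'(\phi)}{\phi-\chi}+\ip{G'(\phi)}{\chi-\phi}\le\frac{15N^{-10}}{\sqrt\eta}+G(\chi)\le\eta.\qedhere
\]
\end{proof}

\section{Tolerant Lipschitz Tester}\label{sec:tester}

Multiplying by $m$ turns a function with values in $\frac1m\Z$ into an integer-valued one, and turns the Lipschitz property into the $m$-Lipschitz property. We state the theorem in this form.

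\begin{theorem}[Tolerant tester]\label{thm:tester}
For all integers $d\ge2$ and $m\ge1$ and all $0\le\eps_1<\eps_2\le1$, there is an $(\eps_1,\eps_2)$-tolerant tester for the $m$-Lipschitz property of functions $f:\zo^d\to\Z$ that makes
\[
\exp\Big(d^{1/3}\cdot\poly\Big(\frac{\log(dm)}{\eps_2-\eps_1}\Big)\Big)
\]
queries. There is also a nonadaptive tester with $\sqrt d$ in place of $d^{1/3}$.
\end{theorem}

We show that violations can be routed by spread flows (Section~\ref{sec:routing}), and then describe and analyze the tester (Sections~\ref{sec:algorithm} and~\ref{sec:analysis}).

\subsection{Routing Violations by Spread Flows}\label{sec:routing}

In this subsection, the graph is the hypercube with both orientations of every edge. Let $\cV$ be the set of nonnegative edge vectors $v$ with $\sum_{e\ni z}v_e^2\le1$ for all vertices $z$.

\begin{claim}[Isoperimetry for the Lipschitz property]\label{claim:iso}
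There is $\Gamma=O(\sqrt{\log d})$, with $\Gamma\ge1$, such that every $u:\zo^d\to\R$ satisfies $\ell_1(u,\Lip_m)\le\Gamma\max_{v\in\cV}\ip v{-\nabla u-m}$.
\end{claim}

\begin{proof}
Let $b=(-\nabla u-m)^+$. The maximum in the claim equals $\max_{v\in\cV}\ip vb$, and we denote it by $\beta$. By norm duality, we can write $b=\sum_zb^z$, where $b^z$ is supported on the edges at $z$ and $\E_z(\sum_e(b_e^z)^2)^{1/2}=\beta$. Assign each edge $e$ to an endpoint $z$ with $b^z_e\ge b_e/2$. Let $b_{z,1}\ge b_{z,2}\ge\cdots$ be the values of $b$ on the edges assigned to $z$. Then $\E_z(\sum_jb_{z,j}^2)^{1/2}\le2\beta$.

Let $\cC_0$ (respectively, $\cC_1$) be the class of functions that drop by at most $m$ whenever a bit changes from $0$ to $1$ (respectively, from $1$ to $0$). Then $\Lip_m=\cC_0\cap\cC_1$. For $F(x)=u(x)+m|x|$, we have $\ell_1(u,\cC_0)=\ell_1(F,\Mon)$, and $F$ drops by $b_e$ on each upward edge $e$ that it violates. An edge $e\ni z$ can therefore be violated by $\one[F>t]$ only if $|t-F(z)|\le b_e$. By Facts~\ref{fact:kms} and~\ref{fact:layers} and the Cauchy--Schwarz inequality,
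\[
\ell_1(u,\cC_0)\le2C\,\E_z\int_0^\infty\sqrt{\#\{j:b_{z,j}\ge t\}}\,dt
=2C\,\E_z\sum_jb_{z,j}\big(\sqrt j-\sqrt{j-1}\big)=O(\beta\sqrt{\log d}).
\]
The same bound holds for $\cC_1$, using $F(x)=m|x|-u(x)$.

To combine the two bounds, we use a one-sided form of the averaging operator of~\cite{JR13}. For $i\in[d]$ and $o\in\zo$, the operator $S_{i,o}$ considers every edge $(x,y)$ in direction $i$ with $x_i=o$. If the function drops by more than $m$ on this edge, it moves the two values equally toward each other until the drop is $m$. As a map on $\R^2$, this operation preserves the coordinatewise order, commutes with adding a constant, and does not expand $\ell_1$-distances. For $j\ne i$, the constraints enforced by $S_{j,o'}$ say that the restriction to $\{x_j=o'\}$ is at most $m$ plus the restriction to $\{x_j\ne o'\}$, so $S_{i,o}$ preserves them. It also preserves those enforced by $S_{i,1-o}$. Hence $S_o=S_{d,o}\cdots S_{1,o}$ fixes $\cC_o$ pointwise and does not expand $\ell_1$-distances, and $S_1S_0u\in\Lip_m$. It follows that
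\[
\E|u-S_1S_0u|\le\E|u-S_1u|+\E|u-S_0u|\le2\ell_1(u,\cC_1)+2\ell_1(u,\cC_0).\qedhere
\]
\end{proof}

A path $(z_0,\dots,z_\ell)$ in the hypercube is \emph{violating} for $f$ if $f(z_0)-f(z_\ell)>m\ell$.

\begin{lemma}[Routing]\label{lem:routing}
For every $f$ and all $A,B\subseteq\zo^d$, there are $h\in\Lip_m$ and a spread flow on violating paths from $A$ to $B$ whose value is at least
\[
\frac1{2\Gamma}\Big(\Pr_z[z\in A,\ h(z)<f(z)]+\Pr_z[z\in B,\ h(z)>f(z)]\Big).
\]
\end{lemma}

\begin{proof}
Let $h$ minimize $\Phi(u)=\E[\one_A(f-u)^++\one_B(u-f)^+]$ over $\Lip_m$, and let $\Psi(u)=\Gamma\max_{v\in\cV}\ip v{-\nabla u-m}$. We have $\Psi(h)=0$, and $\Phi$ is $1$-Lipschitz with respect to $\ell_1$-distance. By Claim~\ref{claim:iso}, $h$ minimizes $\Phi+\Psi$ over \emph{all} functions. Thus $0\in\partial\Phi(h)+\partial\Psi(h)$. That is, some $v\in\cV$ attains the maximum in $\Psi(h)$ and has net outflow $\sigma$ with $-\Gamma\sigma\in\partial\Phi(h)$. The latter condition implies that $|\sigma|\le1/\Gamma$ and that
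\begin{itemize}
\item $\sigma(z)>0$ only if $z\in A$ and $h(z)\le f(z)$, and $\sigma(z)=1/\Gamma$ if $z\in A$ and $h(z)<f(z)$;
\item $\sigma(z)<0$ only if $z\in B$ and $h(z)\ge f(z)$, and $\sigma(z)=-1/\Gamma$ if $z\in B$ and $h(z)>f(z)$.
\end{itemize}
Since $v$ attains the maximum, $h$ drops by exactly $m$ on every edge in its support. So the support is acyclic, and $v$ decomposes into paths in such a way that weight $\sigma(z)^+$ starts and weight $\sigma(z)^-$ ends at each $z$. Every such path satisfies $f(z_0)-f(z_\ell)\ge h(z_0)-h(z_\ell)=m\ell$. The inequality is strict if $h(z_0)<f(z_0)$ or $h(z_\ell)>f(z_\ell)$. The violating paths thus form a spread flow whose value is at least $1/\Gamma$ times each of the two probabilities.
\end{proof}

\subsection{The Tester}\label{sec:algorithm}

Let $\gamma=1/\lceil9/(\eps_2-\eps_1)\rceil$. We begin by bounding the range.

\begin{claim}[Range reduction]\label{claim:range}
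There is a power of two $R_0=O(md/\gamma^2)$ such that $O(1/\gamma^2)$ uniform samples of $f$ determine a map $\pi:\Z\to\{0,\dots,R_0\}$ for which, with probability at least $0.99$,
\[
\ell_0(f,\Lip_m)-\gamma\le\ell_0(\pi\circ f,\Lip_m)\le\ell_0(f,\Lip_m).
\]
\end{claim}

\begin{proof}
By the Dvoretzky--Kiefer--Wolfowitz inequality, with probability at least $0.99$, every interval that contains more than a $\gamma$ fraction of the values of $f$ contains a sampled value. Let $Z$ be the union of the intervals $[t-md-1,t+md+1]$ over the sampled values $t$, and let $\pi(t')$ be the length of $Z\cap(-\infty,t']$. This map is $1$-Lipschitz, which gives the second inequality. For the first, suppose that $\pi\circ f$ is $m$-Lipschitz on a set $X$ of density greater than $\gamma$. Some sampled $t$ lies between $\min_Xf$ and $\max_Xf$. The values of $\pi\circ f$ on $X$ span at most $md$, so $f(X)\subseteq[t-md,t+md]$. On this interval $\pi$ is a translation, so $f$ is also $m$-Lipschitz on $X$.
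\end{proof}

From now on, $f$ denotes $\pi\circ f$. The tester maintains a pair $y=(y_1,y_2)$ of functions $\zo^d\to[0,1]$. It is a fractional guess for the sets on which $f$ has to be lowered and raised. For pairs, let $\ip y{y'}=\E[y_1y_1'+y_2y_2']$.

\begin{definition}[Window graph and its loss]
For $g:\zo^d\to\Z$ and an integer $R\ge1$, the graph $H_{g,R}$ has a vertex $(z,t)$ for every $z\in\zo^d$ and every integer $t$ with $-3R<t-g(z)\le3R$. It has an edge from $(z,t)$ to $(z',t-m)$ whenever both are vertices and $|z-z'|=1$. A vertex $(z,t)$ is a \emph{source} if $t\le f(z)$ and a \emph{sink} otherwise. For a function $\phi$ on the vertices, define
\[
\big(\err_\phi(z,t),\,Y(z,t)\big)=
\begin{cases}\big(1-\phi(z,t),\ y_1(z)\big)&\text{at sources},\\
\big(\phi(z,t),\ y_2(z)\big)&\text{at sinks}.\end{cases}
\]
The \emph{residual} of $\phi$ is $r=(\err_\phi-Y)^+$, and the loss is $\cL_y(\phi)=\frac12\|r\|^2$. Let $\bar r=(\bar r_1,\bar r_2)$, where $\bar r_1(z)$ and $\bar r_2(z)$ are $\frac1{6R}$ times the sums of $r(z,t)$ over the sources and over the sinks of the form $(z,t)$, respectively.
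\end{definition}

Let $n_0=1+\log_2R_0$ be the number of scales, and set $\xi=\gamma^2/(200\Gamma n_0)$ and $\eta=\xi^2/4$. Let $N$ be a sufficiently large constant power of $dm/\gamma$. The operation $\mathrm{clip}$ truncates all values to $[0,1]$.

\begin{algorithm}[H]
\caption{Tolerant Lipschitz tester}\label{alg:tester}
\textbf{Input:} Query access to $f:\zo^d\to\{0,\dots,R_0\}$, parameters $m,\eps_1,\eps_2$, and $s\in[d^{1/3},\sqrt d]$\\
\textbf{Subroutine:} \textsc{Solve} (see Theorem~\ref{thm:solver}), run with parameters $s,\eta,N$\\
\textbf{Output:} accept or reject
\begin{algorithmic}[1]
\State Set $y\gets(0,0)$
\For{$\lfloor2/\xi^2\rfloor+1$ phases}
\State Estimate $\E[y_1+y_2]$ within $\gamma$ by sampling
\If{the estimate exceeds $\eps_1+2\gamma$}
\State Set $y\gets\mathrm{clip}(y-\gamma/2)$ and start the next phase\label{line:down}
\EndIf
\For{$\tau\in\{\gamma,2\gamma,\dots,1\}$}
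\State Set $g\gets0$
\For{$R=R_0,R_0/2,\dots,1$}
\State Set $\phi\gets\textsc{Solve}(H_{g,R},\cL_y)$, and let $r$ be the residual of $\phi$
\State Estimate $\E\,r$ within $\xi$ by sampling
\If{the estimate exceeds $2\xi$}
\State Set $y\gets\mathrm{clip}(y+\bar r)$ and start the next phase\label{line:up}
\EndIf
\State Set $g(z)\gets g(z)-R+\#\{t:\ -R<t-g(z)\le R,\ \phi(z,t)>\tau\}$ for all $z$\label{line:center}
\EndFor
\EndFor
\State \textbf{accept}
\EndFor
\State \textbf{reject}
\end{algorithmic}
\end{algorithm}

\subsection{Analysis of the Tester}\label{sec:analysis}

Call an execution \emph{good} if all calls to \textsc{Solve} succeed and all estimates are accurate.

\begin{lemma}[Completeness]\label{lem:complete}
If $\ell_0(f,\Lip_m)\le\eps_1$, then every good execution accepts.
\end{lemma}

\begin{proof}
Let $h\in\Lip_m$ be closest to $f$, and let $y^*=(\one[h<f],\one[h>f])$. Initially $\|y-y^*\|^2\le1$. It suffices to show that each update of $y$ decreases this quantity by at least $\xi^2/2$. Clipping can only decrease it, so we ignore clipping.

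In Line~\ref{line:down}, we have $\E[y_1+y_2]\ge\E[y_1^*+y_2^*]+\gamma$, so the decrease is at least $\gamma^2-\gamma^2/2\ge\xi^2/2$.

For Line~\ref{line:up}, let $\chi(z,t)=\one[t\le h(z)]$. This is a directed cut of $H_{g,R}$ because $h$ is $m$-Lipschitz. If $Y^*$ is defined from $y^*$ as $Y$ is from $y$, then $\err_\chi\le Y^*$. The optimality guarantee of Theorem~\ref{thm:solver} says that $\ip r{\err_\phi-\err_\chi}\le\eta$. Therefore
\[
\ip{\bar r}{y^*-y}=\ip r{Y^*-Y}\ge\ip r{\err_\chi-Y}\ge\ip r{\err_\phi-Y}-\eta=\|r\|^2-\eta.
\]
Also, $\|\bar r\|\le\|r\|$ by Jensen's inequality, and $\|r\|\ge\E\,r\ge\xi$. The decrease is $2\ip{\bar r}{y^*-y}-\|\bar r\|^2\ge\|r\|^2-2\eta\ge\xi^2/2$.
\end{proof}

For soundness, consider the accepting phase of a good execution, during which $y$ is fixed. Define
\[
A_\tau=\{z:y_1(z)\le1-\tau-\gamma\},\qquad B_\tau=\{z:y_2(z)\le\tau-\gamma\}.
\]

\begin{claim}\label{claim:noflow}
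For each $\tau\in\{\gamma,2\gamma,\dots,1\}$, every spread flow on violating paths from $A_\tau$ to $B_\tau$ has value at most $\gamma/(2\Gamma)$.
\end{claim}

\begin{proof}
Fix such a flow and follow the loop over $R$ for this $\tau$. For a path $(z_0,\dots,z_\ell)$ of the flow, let $t_i=f(z_0)-mi$. The path is \emph{tracked} at scale $R$ if the function $g$ used at this scale satisfies $|g(z_i)-t_i|\le R$ for all $i$. Every path is tracked at scale $R_0$, since $f(z_\ell)<t_i\le f(z_0)$.

A tracked path has $4R$ \emph{lifts} in $H_{g,R}$: for $-2R<j\le2R$, lift $j$ is the path with vertices $(z_i,t_i+j)$. Call a lift \emph{faulty} if the residuals at its two ends and the violations of $\phi$ on its edges add up to at least $\gamma$. If $j\le0$, then lift $j$ starts at a source, where $\phi\ge1-y_1(z_0)-r\ge\tau+\gamma-r$. Unless the lift is faulty, $\phi>\tau$ on all of its vertices. If $j\ge0$, then lift $j$ ends at a sink, where $\phi\le y_2(z_\ell)+r\le\tau-\gamma+r$. Unless the lift is faulty, $\phi<\tau$ on all of its vertices. In particular, lift $0$ is always faulty.

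Consider Line~\ref{line:center} at $z_i$. The $2R$ vertices that it inspects lie on distinct lifts, and exactly $t_i-g(z_i)+R$ of them have $j\le0$. So the new value of $g(z_i)$ differs from $t_i$ by at most the number of faulty lifts. Say that a path \emph{fails} at scale $R$ if it is tracked and has more than $R/2$ faulty lifts. A tracked path that does not fail is tracked at scale $R/2$, and a path tracked at scale $1$ fails. Hence every path fails at some scale.

Fix a scale, and give every lift of a tracked path the weight of that path. The result is a spread flow in $H_{g,R}$: distinct lifts of one path are disjoint, and the edges at a vertex $(z,t)$ project to distinct directed edges at $z$. Since the phase accepts, $\E\,r\le3\xi$. By the feasibility guarantee of Theorem~\ref{thm:solver}, the faulty lifts have value at most $(2\,\E\,r+2\eta)/\gamma\le7\xi/\gamma$. The graph has $6R\cdot2^d$ vertices, so the paths that fail at this scale have value at most $\frac{6R}{R/2}\cdot7\xi/\gamma=84\xi/\gamma$. Summing over the scales gives $84n_0\xi/\gamma\le\gamma/(2\Gamma)$.
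\end{proof}

\begin{lemma}[Soundness]\label{lem:sound}
If a good execution accepts, then $\ell_0(f,\Lip_m)\le\eps_1+7\gamma$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:routing} and Claim~\ref{claim:noflow}, for each $\tau$ there is $h\in\Lip_m$ with
\[
\Pr[h\ne f]\le\Pr_z[z\notin A_\tau]+\Pr_z[z\notin B_\tau]+\gamma.
\]
A point $z$ lies outside $A_\tau$ for at most a $y_1(z)+2\gamma$ fraction of the thresholds $\tau$, and outside $B_\tau$ for at most a $y_2(z)+\gamma$ fraction. Averaging over $\tau$ gives $\ell_0(f,\Lip_m)\le\E[y_1+y_2]+4\gamma$. In an accepting phase, $\E[y_1+y_2]\le\eps_1+3\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tester}]
When \textsc{Solve} succeeds, convexity and optimality with $\chi=0$ give $\cL_y(\phi)\le\cL_y(0)+\eta\le1$, so $\|r\|^2\le2$. By Chebyshev's inequality, $N^{O(1)}$ samples make each estimate accurate with probability at least $1-1/N$. There are $O(n_0/(\gamma\xi^2))$ calls and estimates, so the execution is good with probability at least $0.99$. Since $\eps_1+8\gamma<\eps_2$, correctness follows from Claim~\ref{claim:range} and Lemmas~\ref{lem:complete} and~\ref{lem:sound}.

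Creating the tables for $H_{g,R}$ and $\cL_y$ and updating $y$ or $g$ take $O(1)$ rounds each, because $R_0\le N^{O(1)}$. By Theorem~\ref{thm:solver}, the total number of rounds is $\rho=s\cdot\poly(\gamma^{-1}\log(dm))$. The estimates read $N^{O(1)}$ entries, so the tester makes $N^{O(\rho)}$ queries. Setting $s=d^{1/3}$ gives the adaptive tester.

Now set $s=\sqrt d$. Every table entry is attached to a point of the hypercube, and every round reads only entries attached to points within distance $O(\log N)$. So all queries lie within distance $O(\rho\log N)$ of $N^{O(1)}$ uniformly random sample points, which can be drawn in advance. The nonadaptive tester queries these balls in full.
\end{proof}

\section{Lower Bounds}\label{sec:lb}

\begin{theorem}[Lower bounds]\label{thm:lb}
There is an absolute constant $\eps_0>0$ such that, for every $\eps\in(0,\eps_0)$ and all sufficiently large $d$, every $(\eps,\eps_0)$-tolerant tester for the Lipschitz property of functions $f:\zo^d\to\Z$ makes $2^{\Omega(\eps d^{1/3})}$ queries. Every nonadaptive such tester makes $2^{\Omega(\eps\sqrt d)}$ queries.
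\end{theorem}

We construct a pair of distributions for each of the two bounds, and then apply Yao's principle. Both pairs depend on an integer $J\ge1$ that is chosen at the end.

\subsection{Hard Distributions for Adaptive Testers}

Let $k$ be the largest even integer with $k^3\le d$, and let $w=k^2$. \emph{Band} $j$ is the set of points $x$ with $\lfloor|x|/k\rfloor=j$. It is \emph{central} if $|jk-d/2|\le\sqrt d$. For $B\subseteq\zo^d$, define
\[
F_B(x)=\lfloor|x|/k\rfloor+\one_B(x),\qquad f_B(x)=|x|-F_B(x).
\]
If $B$ is upward closed within each band, then $F_B$ increases by $0$, $1$, or $2$ along every upward edge, so $F_B$ is monotone and $f_B$ is Lipschitz. On the other hand, suppose that $x\le y$ lie in one band, $x\in B$, and $y\notin B$. Then $F_B(x)>F_B(y)$ and $f_B(y)-f_B(x)=|x-y|+1$, so the pair violates both properties.

A \emph{piece} is a triple $p=(j,S,A)$, where band $j$ is central and $S,A$ are disjoint $w$-subsets of $[d]$. The piece \emph{covers} $x$ if $x$ is in band $j$ and $x_i=1$ for all $i\in S$. It \emph{contains} $x$ if, in addition, $|x_A|<w/2$. Define
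\[
\lambda_p=\lambda_j=\binom{jk}w^{-1}\binom{d-w}w^{-1},\qquad
\varrho(t)=\binom tw\Big/\binom{2w}w,\qquad M=\frac{2^{-J}}{\varrho(3w/2)}.
\]

\begin{definition}[Hard distributions]
Each distribution samples a multiset of pieces, lets $B$ be the set of points contained in a sampled piece, and outputs $f_B$. All Poisson variables below are independent.
\begin{itemize}
\item In $\Dno$, every piece $p$ is sampled $\mathrm{Poisson}(\lambda_p)$ times.
\item In $\Dyes$, for every central band $j$ and every $2w$-subset $W\subseteq[d]$, create $\mathrm{Poisson}(\nu_j)$ \emph{clusters}, where $\nu_j=\lambda_j\binom{2w}w/M$. Each of these clusters contributes $\mathrm{Poisson}(M/\binom{2w}w)$ copies of every piece $(j,S,A)$ with $S\cup A=W$.
\end{itemize}
\end{definition}

In both distributions, the expected number of copies of $p$ is $\lambda_p$. Fix $x$ in a central band $j$. The expected number of sampled pieces that cover $x$ is
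\[
\Lambda(x)=\binom{|x|}w\Big/\binom{jk}w,\qquad\text{and}\qquad1\le\Lambda(x)\le\Big(1+\frac k{jk-w}\Big)^w\le e^3.
\]
For a uniformly random piece covering $x$, the variable $|x_A|$ is hypergeometric with mean $w\frac{|x|-w}{d-w}=\frac w2+O(k)$ and variance $\Theta(k^2)$. Let $\mu_x(i)=\Pr[|x_A|=w/2+i]$. By the local limit theorem for the hypergeometric distribution,
\begin{equation}\label{eq:llt}
\mu_x(i)=O(1/k)\text{ for all }i,\qquad\mu_x(i)=\Omega(1/k)\text{ for }|i|\le k.
\end{equation}

\begin{lemma}[Distance to Lipschitzness]\label{lem:distances}
The expectation of $\ell_0(f_B,\Lip_1)$ is $O(J/k)$ under $\Dyes$ and $\Omega(1)$ under $\Dno$. The same holds for $\ell_0(F_B,\Mon)$.
\end{lemma}

\begin{proof}
Consider $\Dyes$. The set $B^+\supseteq B$ of covered points is upward closed within each band, so it suffices to bound $\Pr[x\in B^+\setminus B]$ for $x$ in a central band $j$. This event requires a cluster with $|x_W|\ge3w/2$ that has a piece covering $x$. If $|x_W|=3w/2+i$, then the expected number of such pieces in the cluster is $M_i=M\varrho(3w/2+i)$. For $w\le t<2w$ we have $\varrho(t+1)/\varrho(t)=\frac{t+1}{t+1-w}\ge2$, so $M_i\ge2^{i-J}$ for $0\le i\le w/2$. Counting the pieces that cover $x$ shows that the sum of $\nu_jM_i$ over all $W$ with $|x_W|=3w/2+i$ equals $\Lambda(x)\mu_x(i)$. By \eqref{eq:llt},
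\[
\Pr[x\in B^+\setminus B]\le\sum_{i\ge0}\ \sum_{W:\,|x_W|=3w/2+i}\nu_j\min(1,M_i)
\le\sum_{i\ge0}\Lambda(x)\mu_x(i)\min(1,2^{J-i})=O(J/k).
\]

Now consider $\Dno$. For each $A$ and each $1\le i\le k/4$, fix a perfect matching of comparable points between levels $w/2-i$ and $w/2+i$ of $\zo^A$. It exists because the comparability graph between these levels is regular. Suppose that $p=(j,S,A)$ covers $x$, that $|x|<jk+k/2$, and that $|x_A|=w/2-i$ for such an $i$. Obtain $y$ from $x$ by replacing $x_A$ with its partner. Then $y\ge x$ is also in band $j$. Call the triple $(p,x,y)$ \emph{isolated} if $p$ is sampled exactly once and no other sampled piece covers $y$. This has probability $\lambda_pe^{-\Lambda(y)}=\Omega(\lambda_p)$. In an isolated triple, $p$ is the only sampled piece that covers $x$ or $y$. So $x\in B$ and $y\notin B$, and each of the two points determines the triple. Isolated triples thus give disjoint violated pairs. By \eqref{eq:llt}, every $x$ in the lower half of a central band is the lower point of $\Omega(\Lambda(x)\sum_{1\le i\le k/4}\mu_x(-i))=\Omega(1)$ isolated triples in expectation. A constant fraction of all points lie in these lower halves.
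\end{proof}

\begin{lemma}[Indistinguishability]\label{lem:adaptive}
A deterministic adaptive algorithm with $q$ queries distinguishes $\Dyes$ from $\Dno$ with advantage at most $e^3q^22^{-J}$.
\end{lemma}

\begin{proof}
Strengthen the oracle so that it returns the multiset of all sampled pieces that contain the queried point. This determines the values of $f_B$ and $F_B$. Fix a possible transcript. Let $Q$ be the set of all pieces, sampled or not, that contain at least one of its queries. The transcript specifies a multiplicity $n_p$ for each $p\in Q$, and the algorithm produces it if and only if the sample has these multiplicities. Its probability under $\Dno$ is
\[
P_{\mathrm{no}}=\prod_{p\in Q}e^{-\lambda_p}\lambda_p^{n_p}/n_p!\,.
\]

Under $\Dyes$, call the multiset of pieces from $Q$ that a cluster contributes its \emph{trace}. A piece with $S\cup A=W$ can contain $x$ only if $|x_W|<3w/2$. So the expected size of the trace of any one cluster is at most $qM\varrho(3w/2)=q2^{-J}$. By Poisson splitting, the number of clusters whose trace is a single copy of $p$ is Poisson with mean $\lambda_p'\ge\lambda_pe^{-q2^{-J}}$. The number of clusters with a trace of size at least two is Poisson with some mean $\lambda''$, and all these variables are independent. Moreover, $\lambda''+\sum_{p\in Q}\lambda'_p\le\sum_{p\in Q}\lambda_p$, because the right side is the expected total size of the traces. Counting only the outcomes in which no trace has size at least two, we get
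\[
P_{\mathrm{yes}}\ge e^{-\lambda''}\prod_{p\in Q}e^{-\lambda_p'}(\lambda_p')^{n_p}/n_p!\ \ge\ P_{\mathrm{no}}\Big(1-q2^{-J}\sum_{p\in Q}n_p\Big).
\]
The statistical distance between the transcripts is therefore at most $q2^{-J}$ times the expected number of pieces revealed under $\Dno$. Under $\Dno$, the multiplicities that have not yet been examined are independent of the history. Each query thus reveals at most $e^3$ new pieces in expectation.
\end{proof}

\subsection{Hard Distributions for Nonadaptive Testers}

Let $A\subseteq[d]$ be a uniformly random set of size $a=2\lfloor d/4\rfloor$, let $\bar A$ be its complement, and let $\beta:\zo^{\bar A}\to\zo$ be a uniformly random function. Call $x$ \emph{low} if $|x_A|\le a/2-J$ and \emph{high} if $|x_A|\ge a/2+J$. Let $f(x)=|x_A|-b(x)$, where $b(x)=\beta(x_{\bar A})$ on low points and $b(x)=0$ on points that are neither low nor high. On high points, let $b(x)=\beta(x_{\bar A})$ in $\Dyes'$ and $b(x)=1-\beta(x_{\bar A})$ in $\Dno'$.

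\begin{lemma}\label{lem:nonadaptive}
The expectation of $\ell_0(f,\Lip_1)$ is $O(J/\sqrt d)$ under $\Dyes'$ and at least $\frac14-O(J/\sqrt d)$ under $\Dno'$. A deterministic nonadaptive algorithm with $q$ queries distinguishes them with advantage at most $q^24^{-J}$.
\end{lemma}

\begin{proof}
All but an $O(J/\sqrt d)$ fraction of the points are low or high. On those points, a function from $\Dyes'$ agrees with the Lipschitz function $|x_A|-\beta(x_{\bar A})$. Under $\Dno'$, in every subcube with $\beta(x_{\bar A})=1$, the low points can be matched to high points above them, and all matched pairs are violated. Given $A$, the answers have the same distribution in the two cases unless a low query and a high query agree on $\bar A$. Two such queries differ in at least $2J$ coordinates, all of which lie in $A$. For a fixed pair of queries, this has probability at most $2^{-2J}$.
\end{proof}

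\subsection{Proof of the Lower Bounds}

\begin{proof}[Proof of Theorem~\ref{thm:lb}]
Choose $\eps_0\le1/10$ so that the expected distance under $\Dno$ is at least $2\eps_0$. Set $J=\lfloor c\,\eps k\rfloor$ for the adaptive bound and $J=\lfloor c\,\eps\sqrt d\rfloor$ for the nonadaptive one, where $c>0$ is a small absolute constant. By Lemmas~\ref{lem:distances} and~\ref{lem:nonadaptive}, in both cases the expected distance is at most $\eps\eps_0/4$ under the yes distribution and at least $2\eps_0$ under the no distribution. So a yes function has distance greater than $\eps$ with probability at most $\eps_0/4$, and a no function has distance at least $\eps_0$ with probability at least $\eps_0$.

Repeat the tester $O(1)$ times to reduce its error to $\eps_0/4$. It then rejects with probability at most $\eps_0/2$ under the yes distribution and at least $3\eps_0/4$ under the no distribution. Some fixing of its random bits keeps advantage $\eps_0/4$. By Lemmas~\ref{lem:adaptive} and~\ref{lem:nonadaptive}, it makes $\Omega(2^{J/2})$ queries.
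\end{proof}

\section{Applications}\label{sec:apps}

\begin{corollary}[Real-valued functions]
For all constants $0\le\eps_1<\eps_2\le1$ and all $\delta\in(0,1)$, there is an algorithm that makes $2^{d^{1/3}\polylog(d/\delta)}$ queries to $f:\zo^d\to\R$ and, with probability at least $2/3$, accepts if $\ell_0(f,\Lip_1)\le\eps_1$ and rejects if $\ell_0(f,\Lip_{1+\delta})\ge\eps_2$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:tester} to $\lfloor mf\rfloor$ with $m=\lceil1/\delta\rceil$. If $f$ is Lipschitz on a set $X$, then $\lfloor mf\rfloor$ is $m$-Lipschitz on $X$. If $\lfloor mf\rfloor$ is $m$-Lipschitz on $X$, then $|f(x)-f(y)|\le|x-y|+1/m\le(1+\delta)|x-y|$ for distinct $x,y\in X$.
\end{proof}

\begin{corollary}[Monotonicity]
The upper bounds of Theorem~\ref{thm:tester} hold for tolerant monotonicity testing of functions $F:\zo^d\to\{0,\dots,m\}$. The adaptive lower bound of Theorem~\ref{thm:lb} holds for this problem whenever $m\ge Cd^{1/6}$, where $C$ is an absolute constant.
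\end{corollary}

\begin{proof}
Let $f(x)=m|x|-F(x)$. Then
\[
f(y)-f(x)-m|x-y|=F(x)-F(y)-2m\cdot\#\{i:x_i>y_i\},
\]
which is positive if and only if $x\le y$ and $F(x)>F(y)$. So $f$ is $m$-Lipschitz on exactly those sets on which $F$ is monotone. Partial functions with either property extend to the whole cube, so $\ell_0(f,\Lip_m)=\ell_0(F,\Mon)$. This gives the upper bounds.

For the lower bound, let $j_0$ and $j_1$ be the first and last central bands, so that $j_1-j_0=O(d^{1/6})$. Truncate $F_B$ to $[j_0,j_1+1]$ and subtract $j_0$. This does not increase the distance to monotonicity, and it preserves all violated pairs within central bands. So Lemmas~\ref{lem:distances} and~\ref{lem:adaptive} apply as before.
\end{proof}

A local Lipschitz filter answers queries to a function $g$ that is determined by $f$ and a random seed, by making \emph{lookups} to $f$. Following~\cite{LLRV25}, we call it \emph{$\ell_0$-respecting with blowup $\lambda$} if, with probability at least $9/10$ over the seed, $g$ is Lipschitz and $\Pr[f\ne g]\le\lambda\,\ell_0(f,\Lip_1)$.

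\begin{corollary}[Local filters on a random query]
For every constant $\lambda\ge1$ and every $\ell_0$-respecting local Lipschitz filter with blowup $\lambda$, there is $f:\zo^d\to\Z$ on which the expected number of lookups for a uniformly random query is $2^{\Omega(d^{1/3})}$.
\end{corollary}

\begin{proof}
Suppose the expectation is at most $q$ for every $f$. Use $O(1)$ random queries to estimate $\Pr[f\ne g]$ within $\eps_0/5$ with probability $9/10$, and accept if the estimate is below $3\eps_0/4$. By Markov's inequality, stopping after $O(q)$ lookups adds at most $1/10$ to the error probability. The result is an $(\eps_0/(2\lambda),\eps_0)$-tolerant tester with $O(q+1)$ queries, so Theorem~\ref{thm:lb} applies.
\end{proof}

\end{document}
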